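\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title{Coercivity of stable nonlocal forms with measurable jump directions}
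\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quadratic forms $\iint (u(x+h)-u(x))^2\,\nu_x(dh)\,dx$, where $\nu_x$ is a non-degenerate $\alpha$-stable L\'evy measure which may be singular and is only measurable in $x$. For such kernels we prove the coercivity in $H^{\alpha/2}$ conjectured by Imbert--Silvestre and Chaker--Silvestre. It holds in every dimension under the usual tail bounds for the kernel and its adjoint. In dimensions two and three it holds without the bound for the adjoint. We also show that removing this bound in a higher dimension would prove the Nikodym conjecture in that dimension.
\end{abstract}
\maketitle

\begin{small}\textbf{AMS 2020 Mathematics Subject Classification: } Primary 47G20; Secondary 46E35, 60J76, 42B25\end{small}

\begin{small}\textbf{Keywords:} Coercivity, Nonlocal forms, Singular jump measures, Support theorem, Entropy, Nikodym sets\end{small}

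\section{Introduction}

Energy methods for elliptic and parabolic equations start from a coercivity estimate. For an operator of second order this estimate is immediate, since a uniformly positive matrix controls the gradient at each point, however the matrix depends on the point. For a nonlocal operator there is no such pointwise argument. The energy compares $u(x)$ only with the values of $u$ at the points to which a jump from $x$ is allowed. These points may form a few lines which change arbitrarily with $x$.

For this reason coercivity is a hypothesis in the regularity theory of Dyda and Kassmann \cite{DK} and in the weak Harnack inequality for kinetic equations of Imbert and Silvestre \cite{IS}. In \cite{IS}, and in the article \cite{CS} of Chaker and Silvestre, it is conjectured that coercivity follows from the non-degeneracy condition (A2) below. Bux and Hepp \cite{BH} report a counterexample for general kernels, due to Biswas. The kernels that arise from stable processes and from the Boltzmann equation have more structure: they are homogeneous in the jump variable, up to bounded factors. For singular kernels of this type with variable directions, the best result known to us is that of \cite{BH}, where the directions are Lipschitz continuous. In this work we prove coercivity with no regularity in $x$.

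Let $d\ge2$ and $\alpha\in(0,2)$. A \emph{kernel} is a family $(\nu_x)_{x\in\R^d}$ of Borel measures on $\R^d\setminus\{0\}$ which is Borel measurable in $x$. For an open set $\Omega\subset\R^d$ and $\sigma\in(0,1)$ put
\[
\cE_\Omega(u)=\int_\Omega\int \one_\Omega(x+h)\,|u(x+h)-u(x)|^2\,\nu_x(dh)\,dx,
\qquad
[u]_{\sigma,\Omega}^2=\int_\Omega\int_\Omega\frac{|u(x)-u(y)|^2}{|x-y|^{d+2\sigma}}\,dy\,dx .
\]
Each theorem below says which of the following conditions it uses.

\begin{assumption}
Let $\Lambda\ge1$, $R_0\in(0,\infty]$ and $m\in\R$. For all $x\in\R^d$, all finite $r\in(0,R_0]$, all $t\in(0,1]$, all unit vectors $e$ and all Borel functions $f\ge0$:
\begin{enumerate}
\item[(A1)] $\nu_x(\{|h|>r\})\le\Lambda r^{-\alpha}$;
\item[(A2)] $\int_{|h|\le r}(h\cdot e)_+^2\,\nu_x(dh)\ge\Lambda^{-1}r^{2-\alpha}$;
\item[(A3)] $\int_{|h|\le R_0}f(th)\,\nu_x(dh)\le\Lambda t^{m}\int f(h)\,\nu_x(dh)$;
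\item[(A4)] $\int_{\R^d}\int_{|h|>r}f(y+h)\,\nu_y(dh)\,dy\le\Lambda r^{-\alpha}\int_{\R^d}f(y)\,dy$.
\end{enumerate}
\end{assumption}

Conditions (A1) and (A4) are the tail bounds for the kernel and its adjoint used in \cite{IS}. They coincide if the kernel is symmetric, that is, if $\nu_x(dh)\,dx$ is invariant under the exchange of $x$ and $x+h$. Condition (A3) with $m=\alpha$ holds whenever $\nu_x$ is comparable to a \emph{stable kernel}, given in polar coordinates by $\rho^{-1-\alpha}\,d\rho\,\mu_x(d\theta)$ with arbitrary finite measures $\mu_x$ on the sphere. With $m=-d$ it holds for every kernel with a density that is non-increasing along rays.

Our guiding example is the jump kernel of the system $dX_t=A(X_{t-})\,dZ_t$, where $Z$ has independent symmetric $\alpha$-stable components. Up to a constant it is
\begin{equation}\label{eq:matrix}
\int f(h)\,\nu_x(dh)=\sum_{j=1}^d\int_{\R}f(t\,a_j(x))\,\frac{dt}{|t|^{1+\alpha}},
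\end{equation}
where $a_j(x)$ is the $j^{\text{th}}$ column of $A(x)$. It satisfies (A1)--(A3) as soon as $A$ is measurable and $A$, $A^{-1}$ are bounded.

\subsection*{Notation}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$ and $[u]_\sigma=[u]_{\sigma,\R^d}$. The space $H^\sigma(\Omega)$ consists of all $u\in L^2(\Omega)$ with $[u]_{\sigma,\Omega}<\infty$. The letters $c$ and $C$ denote positive constants which may change from line to line. We call $\Omega$ \emph{admissible} if it is a bounded connected Lipschitz open set, or if $\Omega=\R^d$ and $R_0=\infty$.

Our first result holds in all dimensions.

\begin{theorem}\label{thm:all}
Assume \textup{(A1)--(A4)} with $m=\alpha$, and let $\Omega$ be admissible. There is $C=C(d,\alpha,\Lambda,R_0,\Omega)$ such that
\[
C^{-1}[u]_{\alpha/2,\Omega}^2\le\cE_\Omega(u)\le C\,[u]_{\alpha/2,\Omega}^2\qquad\text{for all }u\in H^{\alpha/2}(\Omega).
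\]
If $\Omega$ is a ball of radius at most $R_0$, then $C$ depends only on $d$, $\alpha$ and $\Lambda$.
\end{theorem}

Without (A4), jumps from a large set may all land in a very small set. This is the phenomenon behind Kakeya and Nikodym sets. A \emph{$\delta$-tube} is the $\delta$-neighborhood of a unit segment.

\begin{definition}\label{def:K}
We say that $(\mathrm K_d)$ holds if for every $\eps>0$ there are $q\ge1$ and $c>0$ with the following property. Let $\delta,\theta\in(0,1]$, let $\mathbb T$ be a family of $\delta$-tubes in $\R^d$ with $\delta$-separated directions, and let $G$ be a measurable set with $|G\cap T|\ge\theta|T|$ for all $T\in\mathbb T$. Then
\[
|G|\ge c\,\delta^{\eps}\theta^{q}\sum_{T\in\mathbb T}|T|.
\]
\end{definition}

This is a discretized form of the Kakeya conjecture. It was proved for $d=2$ by C\'ordoba \cite{Cor}, and for $d=3$ by Wang and Zahl \cite[Theorem 1.2]{WZ}. The latter state it for small $\delta$ and tubes in a unit ball. The form above follows by summing over a boundedly overlapping family of unit balls; for $\delta$ bounded from below it is trivial.

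\begin{theorem}\label{thm:low}
Let $d\in\{2,3\}$, or more generally let $(\mathrm K_d)$ hold. Assume \textup{(A1)--(A3)} with some $m\in\R$, and let $\Omega$ be admissible. There is $C=C(d,\alpha,\Lambda,m,R_0,\Omega)$ such that
\[
[u]_{\alpha/2,\Omega}^2\le C\,\cE_\Omega(u)\qquad\text{for all }u\in H^{\alpha/2}(\Omega)\cap C(\Omega).
\]
In particular, for $d\in\{2,3\}$ this holds for \eqref{eq:matrix} with any measurable $A$ such that $A$ and $A^{-1}$ are bounded.
\end{theorem}

We take $u$ continuous here because, without (A4), the value of $\cE_\Omega(u)$ can change when $u$ is changed on a null set.

An input of Kakeya type cannot be avoided in Theorem \ref{thm:low}. Call $\cN\subset\R^d$ a \emph{Nikodym set} if through every point of $\R^d$ there passes a line which contains a unit segment lying in $\cN$. The Nikodym conjecture asserts that such sets have Hausdorff dimension $d$, see \cite{Mat}.

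\begin{theorem}\label{thm:nik}
Let $d\ge2$ and $\alpha\in(0,1)$. Suppose there is $C$ such that $[u]_{\alpha/2,B_1}^2\le C\,\cE_{B_1}(u)$ for all Lipschitz functions $u$ and all kernels \eqref{eq:matrix} with $A$ measurable and $\|A(x)-I\|\le1/2$ for all $x$. Then every Nikodym set in $\R^d$ has Hausdorff dimension at least $d-\alpha$. If the hypothesis holds for all $\alpha\in(0,1)$, the Nikodym conjecture is true in $\R^d$.
\end{theorem}

We now compare these results with the literature.

Dyda \cite{Dyd} treats kernels which are bounded from below on a fixed cone, and Bux, Kassmann and Schulze \cite{BKS} allow the cone to depend measurably on the point. Chaker and Silvestre \cite{CS} only require that $\nu_x$ dominate $c|h|^{-d-\alpha}\,dh$ on a fixed proportion of each ball containing the origin. All these kernels have an absolutely continuous part. Singular kernels are admitted in \cite{DK} if they dominate a suitable kernel which does not depend on $x$.

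Bux and Hepp \cite{BH} prove coercivity for truncated versions of \eqref{eq:matrix}, weighted by a Jacobian, when the columns $a_j$ are Lipschitz continuous. In that case the maps $x\mapsto x+ta_j(x)$ are bi-Lipschitz for small $|t|$, so Theorem \ref{thm:all} applies to the short jumps. Theorem \ref{thm:all} also applies whenever $A$ takes finitely many invertible values. For instance, let $F\subset\R^2$ be any Borel set, and let jumps from $F$ follow the two axes and jumps from $F^c$ follow the two diagonals. None of the results above covers this kernel. For symmetric kernels, Theorem \ref{thm:all} supplies the comparability on balls which is the main hypothesis for the weak Harnack inequality and the H\"older estimates in \cite{DK}.

Our theorems are a priori estimates in $H^{\alpha/2}$, whereas \cite{CS} and \cite{BH} cover all measurable functions. Also, \cite{CS} does not need (A3). Our constants come from a compactness argument, and we make no claim about their behavior as $\alpha\to2$. Progress on the conjecture by Behn, Colombo, Fern\'andez-Real, Grube, Prasad and Ros-Oton is announced in \cite{BH}. We have seen neither that work nor the counterexample of Biswas, and we use neither.

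The method comes from Chaker's proof of H\"older regularity for anisotropic systems \cite{Cha}, which builds on Bass and Chen \cite{BC}. There the process is steered to a target by jumps along the available directions, each of which shortens the remaining distance by a fixed factor. The resulting support theorem is improved to an estimate for hitting measurable sets, and this estimate controls oscillations. We carry out these steps for a Markov chain in discrete time built from the kernel. Such a chain does not move between two jumps, so the steering needs no continuity of the directions.

The new ingredient is the hitting estimate, Theorem \ref{thm:escape}. It says that the chain leaves a sparse union of small cubes in a number of steps which stays bounded as the cubes shrink. The reason is that a jump direction contains a limited amount of information, and so it cannot be correlated with the position at many scales. This use of the chain rule is akin to Tao's entropy decrement argument \cite{Tao16} and to the multiscale entropy methods of Hochman \cite{Hoc}.

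\subsection*{Structure of the article}
Section \ref{sec:def} introduces the chains and shows that they do not compress sets too much. Section \ref{sec:support} contains the support theorem and the hitting estimate. Theorems \ref{thm:all} and \ref{thm:low} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:nik} in Section \ref{sec:nik}.

\section{Definitions and auxiliary results}\label{sec:def}

We first isolate the part of a kernel which acts at one scale.

\begin{definition}
Let $\lambda\in(0,1)$. A \emph{$\lambda$-field} is a Borel family $\pi=(\pi_x)_{x\in\R^d}$ of probability measures on $\overline{B_1}$ such that
\[
\int(v\cdot e)_+^2\,\pi_x(dv)\ge\lambda\qquad\text{for all }x\in\R^d\text{ and }|e|=1 .
\]
For $\rho\in(0,1]$ and a finite non-empty set $\cR\subset(0,1]$ put
\[
P_\rho f(x)=\int\int_0^1f(x+\rho tv)\,dt\,\pi_x(dv),\qquad P=\frac1{\#\cR}\sum_{\rho\in\cR}P_\rho .
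\]
The \emph{$(\pi,\cR)$-chain} is the Markov chain $(X_l)_{l\ge0}$ with transition operator $P$.
\end{definition}

We write $\PP^x$ for the law of the chain started at $x$, and set $T_D=\inf\{l\ge0:X_l\in D\}$ and $\tau_D=T_{D^c}$. A \emph{$\delta$-cube} is a set $\delta(j+[0,1)^d)$ with $j\in\Z^d$. A \emph{$\delta$-step function} is a function which is constant on every $\delta$-cube. We denote by $f^\delta$ the $\delta$-step function which has the same mean as $f$ on every $\delta$-cube.

\begin{definition}
A family $\cF$ of $\lambda$-fields is \emph{tame} if for every $\eps>0$ there are $q\in[1,\infty)$ and $C$ such that
\begin{equation}\label{eq:tame}
\|P_\rho f\|_q^q\le C\delta^{-\eps}\|f\|_q^q
\end{equation}
for all $\pi\in\cF$, all $\rho,\delta\in(0,1]$ and all $\delta$-step functions $f\ge0$.
\end{definition}

Suppose that (A1) and (A2) hold. By (A1), $\int_{|h|\le r}|h|^2\,\nu_x(dh)\le\frac{2\Lambda}{2-\alpha}r^{2-\alpha}$. Hence there is $\kappa=\kappa(\alpha,\Lambda)\in(0,1)$ such that, for $r\le R_0$,
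\begin{equation}\label{eq:annulus}
\int_{\kappa r<|h|\le r}(h\cdot e)_+^2\,\nu_x(dh)\ge\frac{r^{2-\alpha}}{2\Lambda},
\qquad
\frac{r^{-\alpha}}{2\Lambda}\le\nu_x(\{\kappa r<|h|\le r\})\le\Lambda(\kappa r)^{-\alpha}.
\end{equation}
For $z\in\R^d$ and $r\le R_0$ let $\pi^{z,r}_x$ be the law of $h/r$, where $h$ is distributed according to the normalized restriction of $\nu_{z+rx}$ to $\{\kappa r<|h|\le r\}$. By \eqref{eq:annulus}, $\pi^{z,r}$ is a $\lambda$-field with $\lambda=\kappa^\alpha/(2\Lambda^2)$.

\begin{proposition}\label{prop:dual}
Fix $d,\alpha,\Lambda$. The fields $\pi^{z,r}$ of all kernels which satisfy \textup{(A1)--(A4)} with $m=\alpha$ form a tame family.
\end{proposition}

\begin{proof}
Let $f\ge0$, $F(y)=f((y-z)/r)$ and $t\in(0,1]$. We use \eqref{eq:annulus}, then (A3) for the function $h\mapsto F(y+h)\one_{\{|h|>\kappa tr\}}$, and then (A4). This gives
\[
\iint f(x+tv)\,\pi_x^{z,r}(dv)\,dx
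\le2\Lambda^2r^{\alpha-d}t^\alpha\int\int_{|h|>\kappa tr}F(y+h)\,\nu_y(dh)\,dy
\le2\Lambda^3\kappa^{-\alpha}\int f .
\]
So \eqref{eq:tame} holds with $q=1$, even without the factor $\delta^{-\eps}$.
\end{proof}

The next proof passes from Kakeya to Nikodym estimates by the projective transformation of Tao \cite{Tao99}.

\begin{proposition}\label{prop:kakeya}
If $(\mathrm K_d)$ holds, the family of all $\lambda$-fields is tame.
\end{proposition}

\begin{proof}
Fix $\eps>0$, and write $G_\delta$ for the open $\delta$-neighborhood of a set $G$.

\emph{Step 1.} Let $G$ be open and $\delta,\theta\in(0,1]$. Let $E$ be the set of all $x$ such that, for some $v\in[-1,1]^{d-1}$,
\[
|\{t\in[0,1]:x+t(v,1)\in G\}|>\theta .
\]
By Fatou's lemma $E$ is open. We claim that there is $q_1=q_1(d,\eps)$ with
\begin{equation}\label{eq:slice}
|E|\le C\delta^{-\eps}\theta^{-q_1}|G_\delta| .
\end{equation}
Let $E_0=\{y\in[0,1]^{d-1}:(y,0)\in E\}$, and let $Y$ be a maximal $\delta$-separated subset of $E_0$. Put $W=[-2,2]^{d-1}\times[\theta/2,1]$, and consider the involution $\Psi(y,t)=(y/t,1/t)$. It maps $(y+tv,t)$ to $(v,0)+t^{-1}(y,1)$.

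For $y\in Y$ and the corresponding $v$, the set of $t\in[\theta/2,1]$ with $(y+tv,t)\in G$ has measure at least $\theta/2$. Therefore a segment with direction $(y,1)$ and length at most $C/\theta$ meets $\Psi(G\cap W)$ in a set of length at least $\theta/2$. So some unit segment $I_y$ with this direction meets $\Psi(G\cap W)$ in a set of length at least $c\theta^2$.

Let $c_0=c_0(d)$ be small, and let $G'$ be the $c_0\delta$-neighborhood of $\Psi(G\cap W)$. The $c_0\delta$-tubes around the segments $I_y$ have $c_0\delta$-separated directions, and $G'$ fills a proportion at least $c\theta^2$ of each. On the $\frac12$-neighborhood of $\Psi(W)$ the derivative of $\Psi$ is bounded by $C(d)$. Hence $\Psi(G')\subset(G\cap W)_\delta$. The Jacobian of $\Psi$ has absolute value $t^{-d-1}$, which is at most $(3/\theta)^{d+1}$ on $\Psi(G')$. Now $(\mathrm K_d)$ gives, for the $(d-1)$-dimensional measure of $E_0$,
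\[
|E_0|\le C\delta^{d-1}\#Y\le C\delta^{-\eps}\theta^{-2q}|G'|\le C\delta^{-\eps}\theta^{-2q-d-1}|G_\delta\cap B_C| .
\]
The same holds for every translate of $[0,1]^{d-1}\times\{0\}$. Summing over the horizontal integer translates and integrating in the last variable gives \eqref{eq:slice}.

\emph{Step 2.} Let $G$ be a union of $\delta$-cubes. If $P_\rho\one_G(x)>\theta$, there is $h$ with $|h|\le1$ and $\int_0^1\one_G(x+th)\,dt>\theta$. The points $x$ for which $|h|_\infty\le\delta$ lie in a set of measure at most $C|G|$.

For the other points, $\ell/2<|h|_\infty\le\ell$ with a dyadic number $\ell\in[\delta,1]$. Dilate by $1/\ell$, and permute and reflect the coordinates so that $h_d=|h|_\infty$. Then $x$ belongs to the set $E$ of Step 1 for the image of $G_\delta$, with the parameters $\delta/\ell$ and $\theta/2$. There are at most $C\log(2/\delta)$ cases, and $|G_{2\delta}|\le C|G|$. Thus
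\[
|\{P_\rho\one_G>\theta\}|\le C\delta^{-2\eps}\theta^{-q_1}|G| .
\]

\emph{Step 3.} For a $\delta$-step function $f\ge0$ and $a>0$ we have $f\le a+\sum_{j\ge0}2^ja\one_{\{f>2^ja\}}$. If $P_\rho f(x)>3a$, then $P_\rho\one_{\{f>2^ja\}}(x)>4^{-j}$ for some $j$. Hence
\[
|\{P_\rho f>3a\}|\le C\delta^{-2\eps}\sum_{j\ge0}4^{jq_1}|\{f>2^ja\}| .
\]
Multiply by $a^{2q_1}$ and integrate in $a$. This yields \eqref{eq:tame} with $q=2q_1+1$ and with $2\eps$ in place of $\eps$.
\end{proof}

The upper estimate in Theorem \ref{thm:all} is essentially known, compare \cite{IS}. We include the short proof.

\begin{proposition}\label{prop:upper}
Assume \textup{(A1)} and \textup{(A4)}, and let $\Omega$ be admissible. Then $\cE_\Omega(u)\le C[u]_{\alpha/2,\Omega}^2$ for all $u\in H^{\alpha/2}(\Omega)$.
\end{proposition}

\begin{proof}
Let $u\in H^{\alpha/2}(\R^d)$ and $g_r(y)=r^{-d}\int_{B_{2r}(y)}|u(y)-u(w)|^2\,dw$. For $|h|\le r$, compare $u(x)$ and $u(x+h)$ with $u(w)$ and average over $w\in B_r(x)$. This gives
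\[
|u(x+h)-u(x)|^2\le C\big(g_r(x)+g_r(x+h)\big).
\]
By (A1) and (A4), the jumps with $r/2<|h|\le r\le R_0$ contribute at most $Cr^{-\alpha}\|g_r\|_1$ to the energy. Summing over dyadic scales, we obtain $\cE_{\R^d}(u)\le C[u]^2_{\alpha/2}+CR_0^{-\alpha}\|u\|_2^2$. If $\Omega$ is bounded, subtract the mean of $u$ and use a bounded extension operator $H^{\alpha/2}(\Omega)\to H^{\alpha/2}(\R^d)$, see \cite{DPV}.
\end{proof}

\section{The support theorem}\label{sec:support}

The results of this section hold for all $\lambda$-fields, tame or not. The first one is the steering argument of \cite{BC} and \cite[Lemma 3.4]{Cha}, in discrete time.

\begin{lemma}\label{lem:steer}
For $\eta\in(0,1)$ there are $k\in\N$ and $c>0$, depending only on $\eta$ and $\lambda$, such that for every $\lambda$-field $\pi$ the $(\pi,\{1\})$-chain satisfies
\[
\PP^x\big(T_{B_\eta(z)}\le k,\ T_{B_\eta(z)}<\tau_{B_3}\big)\ge c\qquad\text{for all }x,z\in B_1 .
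\]
\end{lemma}

\begin{proof}
Let $\theta=\sqrt{\lambda/2}$. Suppose the chain is at $y$, where $w=z-y$ satisfies $\eta\le|w|<2$. The set of $v$ with $v\cdot w\ge\theta|w|$ has $\pi_y$-measure at least $\lambda-\theta^2=\lambda/2$. For such $v$ and $\theta|w|/4\le t\le\theta|w|/2$,
\[
|w-tv|^2\le|w|^2-2t\theta|w|+t^2\le(1-\theta^2/4)|w|^2 .
\]
So with probability at least $\lambda\theta\eta/8$ the next step reduces the distance to $z$ by the factor $(1-\theta^2/4)^{1/2}$. Choose $k$ with $2(1-\theta^2/4)^{k/2}<\eta$. At most $k$ such steps lead into $B_\eta(z)$ without leaving $B_2(z)\subset B_3$. The Markov property gives the claim with $c=(\lambda\theta\eta/8)^k$.
\end{proof}

For the hitting estimate we use the Shannon entropy $\sH$ of random variables with finitely many values. Besides the chain rule and the fact that conditioning does not increase entropy, we need two facts.
\begin{enumerate}
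\item[(E1)] If $Z'$ can take at most $C$ values once $Z$ and $W$ are given, then $\sH(Z'\mid W)\le\sH(Z\mid W)+\log C$.
\item[(E2)] Let $\xi=(\xi_1,\dots,\xi_d)$, and let $\xi^{(j)}$ be $\xi$ with the $j^{\text{th}}$ entry removed. Then $\sum_{j}\sH(\xi^{(j)}\mid W)\ge(d-1)\sH(\xi\mid W)$. This is Han's inequality \cite{Han}.
\end{enumerate}

Fix a $\lambda$-field $\pi$. Let $V_1,\dots,V_d$ be independent with law $\pi_x$, and let $V$ be the matrix with these columns. Then $|\det V|\le1$ and
\[
\EE(\det V)^2=d!\,\det\EE[V_1V_1^{\top}]\ge\lambda^d .
\]
Hence the event $(\det V)^2\ge\beta:=\lambda^d/2$ has probability at least $\beta$. Let $\widehat\pi_x$ be the law of $V$ conditioned on this event. Under $\widehat\pi_x$ the matrix and its inverse are bounded by $C(d,\lambda)$, and the law of each column is at most $\beta^{-1}\pi_x$.

Let $N\ge2$ be an integer. For $y\in\R^d$ put $\langle y\rangle_i=\lfloor N^iy\rfloor\in\Z^d$, which labels the $N^{-i}$-cube containing $y$. Note that $\langle y\rangle_{i+1}$ determines $\langle y\rangle_i$. For a bounded random point $X$ put $\sH_i(X)=\sH(\langle X\rangle_i)$. Given $X$, let $A$ have the law $\widehat\pi_X$, let $U$ be uniform on $[0,1)$ and independent of $(X,A)$, and define
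\[
X^{ij}=X+N^{-i}U\,Ae_j .
\]
For $f\ge0$ we then have
\begin{equation}\label{eq:dom}
\EE f(X^{ij})\le\beta^{-1}\,\EE\,P_{N^{-i}}f(X).
\end{equation}
The next lemma shows that one of these moves increases the entropy, unless $X$ is already well spread.

\begin{lemma}\label{lem:gain}
Let $1\le n_0<n$ be integers, and let $N$ be large, depending on $d$, $\lambda$ and $n$. If
\begin{equation}\label{eq:deficit}
\sH_n(X)\le d\,(n-n_0-d^2-2)\log N,
\end{equation}
then there are $i\in\{n_0,\dots,n-1\}$ and $j\in\{1,\dots,d\}$ with
\[
\sH_{i+1}(X^{ij})\ge\sH_{i+1}(X)+\frac1n\log N .
\]
\end{lemma}

\begin{proof}
In this proof $C$ and $O(\cdot)$ depend only on $d$ and $\lambda$. Let $\bar A=N^{-1}\lfloor NA\rfloor$, taken entrywise. Then $\sH(\bar A)\le d^2\log(3N)$. For large $N$ the matrix $\bar A^{-1}$ is bounded and $\bar A^{-1}A=I+O(1/N)$.

Fix $i$ and set
\[
W=(\langle X\rangle_i,\bar A),\qquad \xi=\lfloor N^{i+1}\bar A^{-1}X\rfloor,\qquad S=\lfloor NU\rfloor .
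\]
The variable $S$ is uniform on $N$ values and independent of $(\xi,W)$. Moreover,
\[
N^{i+1}\bar A^{-1}X^{ij}=\xi+Se_j+O(1).
\]
Thus, given $\bar A$ and $\langle X^{ij}\rangle_{i+1}$, the vector $\xi+Se_j$ can take at most $C$ values. By (E1) and the chain rule,
\[
\sH(\langle X^{ij}\rangle_{i+1}\mid W)+C\ge\sH(\xi+Se_j\mid W)\ge\sH(\xi^{(j)}\mid W)+\sH(\xi_j+S\mid\xi,W)=\sH(\xi^{(j)}\mid W)+\log N .
\]
Given $\bar A$ and $\xi$, the label $\langle X\rangle_{i+1}$ can take at most $C$ values. So (E2) and (E1) give
\[
\max_j\sH(\langle X^{ij}\rangle_{i+1}\mid W)\ge\log N+\frac{d-1}d\,\sH(\langle X\rangle_{i+1}\mid W)-C .
\]
Since $|X^{ij}-X|\le N^{-i}$, the label $\langle X^{ij}\rangle_{i+1}$ leaves at most $3^d$ values for $\langle X\rangle_i$. Hence
\[
\sH_{i+1}(X^{ij})\ge\sH(\langle X\rangle_i,\langle X^{ij}\rangle_{i+1})-C\ge\sH_i(X)+\sH(\langle X^{ij}\rangle_{i+1}\mid W)-C .
\]
Let $g_i=\max_j\sH_{i+1}(X^{ij})-\sH_{i+1}(X)$. We have shown that
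\[
g_i\ge\log N+\frac{d-1}d\,\sH(\langle X\rangle_{i+1}\mid\langle X\rangle_i,\bar A)-\big(\sH_{i+1}(X)-\sH_i(X)\big)-C .
\]
The matrix $\bar A$ is the same for all $i$. So the chain rule gives
\[
\sum_{i=n_0}^{n-1}\sH(\langle X\rangle_{i+1}\mid\langle X\rangle_i,\bar A)=\sH(\langle X\rangle_n\mid\langle X\rangle_{n_0},\bar A)\ge\sH_n(X)-\sH_{n_0}(X)-\sH(\bar A).
\]
Together with \eqref{eq:deficit} this yields
\[
\sum_{i=n_0}^{n-1}g_i\ge(n-n_0-d^2)\log N-\frac1d\sH_n(X)-Cn\ge2\log N-Cn\ge\log N
\]
for large $N$. Hence $g_i\ge\frac1n\log N$ for some $i$.
\end{proof}

A move at scale $N^{-i}$ may lower the entropy at scales finer than $N^{-i-1}$. It hardly changes the entropy at scales $N^{-i}$ and coarser. By giving priority to coarse scales we can therefore iterate Lemma \ref{lem:gain}.

\begin{theorem}\label{thm:escape}
Let $1\le n_0<n$ be integers. There are $k,N_0\in\N$ and $c>0$, depending only on $d$, $\lambda$ and $n$, with the following property. Let $N\ge N_0$ be an integer, $\cR=\{N^{-i}:n_0\le i<n\}$, and let $G$ be a union of $N^{-n}$-cubes with
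\[
|G|\le N^{-dn_0-4d^3}.
\]
Then for every $\lambda$-field $\pi$ and every $x\in\R^d$ the $(\pi,\cR)$-chain satisfies $\PP^x(\tau_G\le k)\ge c$.
\end{theorem}

\begin{proof}
We may assume $G\ne\emptyset$. Put $\omega=1/(4dn^2)$ and
\[
\Phi(X)=\sum_{l=1}^n\omega^l\,\sH_l(X).
\]
Suppose $X$ satisfies \eqref{eq:deficit}, and let $Y=X^{ij}$ be given by Lemma \ref{lem:gain}. For $l\le i$ we have $\sH_l(Y)\ge\sH_l(X)-d\log3$ by (E1). For $i+2\le l\le n$ we have
\[
\sH_l(Y)\ge\sH_{i+1}(Y)\ge\sH_{i+1}(X)\ge\sH_l(X)-dn\log N .
\]
Consequently, for large $N$,
\begin{equation}\label{eq:phi}
\Phi(Y)-\Phi(X)\ge\omega^{i+1}\Big(\frac1n-2dn\omega\Big)\log N-d\log3\ge\frac{\omega^n}{4n}\log N .
\end{equation}

Fix an integer $k>8dn^2\omega^{-n}$, and let $N\ge k$. Start from the constant random point $X=x$, and replace $X$ by $Y$ as long as \eqref{eq:deficit} holds. During the first $k$ moves we have $|X-x|\le kN^{-n_0}\le1$, and so
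\[
0\le\Phi(X)\le\sH_n(X)\le d\log(3N^n)\le2dn\log N .
\]
By \eqref{eq:phi} the procedure stops after $l<k$ moves. Let $X$ now be the final point, so that
\[
\sH_n(X)>\big(d(n-n_0)-d^3-2d\big)\log N .
\]

The point $X$ lies in one of at most $(3kN^{n-n_0})^d$ cubes of side $N^{-n}$. The set $G$ consists of at most $N^{d(n-n_0)-4d^3}$ such cubes. Let $p=\PP(X\in G)$. Conditioning on whether $X\in G$, we get
\[
\sH_n(X)\le\big(d(n-n_0)-4d^3p\big)\log N+d\log(3k)+\log2 .
\]
Since $2d<d^3$, the last two estimates give $p\le1/2$ for large $N$. By \eqref{eq:dom}, the law of $X$ is at most $(n/\beta)^l$ times the law of $X_l$ under $\PP^x$. Therefore $\PP^x(X_l\notin G)\ge\frac12(\beta/n)^k$.
\end{proof}

\section{Proof of Theorems \ref{thm:all} and \ref{thm:low}}\label{sec:proof}

Fix $\sigma\in(0,1)$, $M\ge0$ and a tame family $\cF$ of $\lambda$-fields. For $\pi\in\cF$ put
\[
D_\pi(u)=\int_{B_4}\int\int_0^1|u(x+tv)-u(x)|^2\,t^M\,dt\,\pi_x(dv)\,dx .
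\]
We shall prove a Poincar\'e inequality for $D_\pi$ with a small error term. The proof is by compactness, so we first consider fields $\pi^i\in\cF$ and functions $u_i\in C_c(\R^d)$ with
\begin{equation}\label{eq:limit}
\sup_i\,[u_i]_\sigma<\infty,\qquad u_i\to u\ \text{ in }L^2(\R^d),\qquad D_{\pi^i}(u_i)\to0 .
\end{equation}
By Fatou's lemma $[u]_\sigma<\infty$. Applying Jensen's inequality on each $\delta$-cube gives
\begin{equation}\label{eq:approx}
\|u-u^\delta\|_2^2\le C\delta^{2\sigma}.
\end{equation}
The following lemma turns hitting estimates into bounds for $u$.

\begin{lemma}\label{lem:transfer}
Assume \eqref{eq:limit}. For every $k\in\N$ and $c>0$ there is $C$ with the following property. Let $\delta\in(0,1/d]$, $b\in\R$ and $S=\{u^\delta\le b\}$. Let $\cR\subset(0,1]$ be finite and non-empty, and let $F\subset B_3$ be a Borel set. Suppose that for every $\lambda$-field $\pi$ the $(\pi,\cR)$-chain satisfies
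\begin{equation}\label{eq:hyp}
\PP^x(T_S\le k,\ T_S<\tau_{B_3})\ge c\qquad\text{for all }x\in F .
\end{equation}
Then $|F\cap\{u>b+a\}|\le Ca^{-2}\delta^\sigma$ for all $a>0$.
\end{lemma}

\begin{proof}
Let $\eps=\sigma/k$, take $q$ as in \eqref{eq:tame}, and put $\vartheta=a/(8k)$. Constants do not depend on $\delta,\cR,F,a,b$ or $i$. Fix $i$, and write $w=u_i$ and $\pi=\pi^i$. Let $\widetilde\pi_x$ be the mean of $\pi_{x'}$ over all $x'$ in the $\delta$-cube of $x$. This is again a $\lambda$-field. Let $P$ and $\widetilde P$ be the transition operators of the $(\pi,\cR)$-chain and the $(\widetilde\pi,\cR)$-chain.

\emph{Step 1: a bound for $\widetilde P$.} Call two $\delta$-cubes \emph{adjacent} if their closures meet; this includes equal cubes. If $x$ and $x'$ lie in the same $\delta$-cube, then $x+h$ and $x'+h$ lie in adjacent ones. For a $\delta$-step function $f\ge0$ let $f^*$ be its maximum over adjacent cubes, and put $\widehat Pf=(Pf^*)^\delta$. Then $\widehat Pf$ is a $\delta$-step function and $\widetilde Pf\le\widehat Pf$. By induction and \eqref{eq:tame},
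\begin{equation}\label{eq:iter}
\|\widetilde P^{\,l}f\|_q^q\le\|\widehat P^{\,l}f\|_q^q\le C\delta^{-l\eps}\|f\|_q^q\qquad\text{for }0\le l<k .
\end{equation}

\emph{Step 2: one step of the chain.} Let $o_\delta(y')$ be the maximum of $|w^{\delta/2}(y')-w^\delta(y)|$ over all $y$ whose $\delta$-cube is adjacent to that of $y'$. This is a $\delta/2$-step function. Jensen's inequality gives $\|o_\delta\|_2^2\le C\delta^{2\sigma}[w]_\sigma^2$. Since $w$ is continuous, a telescoping sum shows that
\[
|w^\delta(y)-w(y')|\le\sum_{j\ge0}o_{2^{-j}\delta}(y')\qquad\text{if $y$ and $y'$ lie in adjacent $\delta$-cubes.}
\]
Put
\[
G_j=\Big\{o_{2^{-j}\delta}>\frac{\vartheta}{2(j+1)^2}\Big\},\qquad g=\sum_{j\ge0}\one_{G_j}.
\]
If $g(y')=0$, then $|w^\delta(y)-w(y')|\le\vartheta$ for all $y$ as above. The set $G_j$ is a union of $2^{-j-1}\delta$-cubes, and $|G_j|\le C\vartheta^{-2}(j+1)^4(2^{-j}\delta)^{2\sigma}$. So \eqref{eq:tame} gives
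\[
\|g\|_q+\|Pg\|_q\le C\sum_{j\ge0}\big((2^{-j}\delta)^{-\eps}|G_j|\big)^{1/q}\le C\big(a^{-2}\delta^{2\sigma-\eps}\big)^{1/q}.
\]
Next let
\[
\phi(x')=\one_{B_4}(x')\,P\big(x',\{y':|w(y')-w(x')|>\vartheta\}\big).
\]
For $t_0\in(0,1)$ and $\rho_0=\min\cR$, Chebyshev's inequality on $\{t>t_0\}$ yields
\[
\|\phi\|_q^q\le\|\phi\|_1\le t_0|B_4|+\vartheta^{-2}\rho_0^{-1}(\rho_0t_0)^{-M}D_\pi(w).
\]
Hence $\|\phi\|_q\to0$ as $i\to\infty$.

Let $x\in B_3$, and let $x'$ lie in the $\delta$-cube of $x$, so that $x'\in B_4$. If $g(x')=g(x'+h)=0$ and $|w(x'+h)-w(x')|\le\vartheta$, then $|w^\delta(x+h)-w^\delta(x)|\le3\vartheta$. Averaging over $x'$ and $h$, we find
\[
\widetilde P\big(x,\{y:|w^\delta(y)-w^\delta(x)|>3\vartheta\}\big)\le f(x):=(g+Pg+\phi)^\delta(x)\qquad\text{for }x\in B_3 .
\]
By the estimates above, $\|f\|_q^q\le Ca^{-2}\delta^{2\sigma-\eps}$ if $i$ is large.

\emph{Step 3: conclusion.} Let $Z=\{\sum_{l<k}\widetilde P^{\,l}f\ge c\}$. By \eqref{eq:iter}, for large $i$,
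\[
|Z|\le Ca^{-2}\delta^{2\sigma-k\eps}=Ca^{-2}\delta^\sigma .
\]
Start the $(\widetilde\pi,\cR)$-chain at $x\in F\setminus Z$. The probability that one of its first $k$ steps begins in $B_3$ and changes $w^\delta$ by more than $3\vartheta$ is less than $c$. So by \eqref{eq:hyp} some path reaches a point $y\in S$ in at most $k$ steps, each of which changes $w^\delta$ by at most $3\vartheta$.

For large $i$ we also have $\|w^\delta-u^\delta\|_\infty\le a/16$, because $u_i\to u$ in $L^2$. Therefore
\[
u^\delta(x)\le u^\delta(y)+3k\vartheta+a/8\le b+a/2\qquad\text{for }x\in F\setminus Z .
\]
Thus $F\cap\{u>b+a\}\subset Z\cup\{|u-u^\delta|>a/2\}$, and \eqref{eq:approx} completes the proof.
\end{proof}

We combine this with the two results of Section \ref{sec:support}, using a level set iteration in the manner of De Giorgi.

\begin{lemma}\label{lem:const}
If \eqref{eq:limit} holds, then $u$ is almost everywhere constant in $B_1$.
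\end{lemma}

\begin{proof}
Almost every $z\in B_1$ satisfies $\int|u(y)-u(z)|^2|y-z|^{-d-2\sigma}\,dy<\infty$. Fix such a point $z$ and $\eps>0$. By Chebyshev's inequality,
\begin{equation}\label{eq:start}
|\{u>u(z)+\eps\}\cap B_r(z)|\le C(z,\eps)\,r^{d+2\sigma}\qquad\text{for all }r>0 .
\end{equation}

\emph{Step 1: a bound near $z$.} Choose integers $2\le n_0<n$ such that, with $\gamma=dn_0+4d^3+1$,
\[
(n_0-1)(d+2\sigma)\ge\gamma+1\qquad\text{and}\qquad\sigma n\ge\gamma+1 .
\]
Let $k$ and $c$ be given by Theorem \ref{thm:escape}. For a large integer $J$ and $j\ge J$ put
\[
N_j=2^j,\qquad r_j=N_J^{1-n_0}+N_j^{1-n_0},\qquad a_j=\eps j^{-2},\qquad b_J=u(z)+\eps,\qquad b_{j+1}=b_j+2a_j .
\]
If $J$ is large, then $r_j\le1$ and $b_j\le u(z)+2\eps$. We claim that, for large $J$,
\begin{equation}\label{eq:induction}
|\{u>b_j\}\cap B_{r_j}(z)|\le N_j^{-\gamma}\qquad\text{for all }j\ge J .
\end{equation}
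For $j=J$ this follows from \eqref{eq:start} and the choice of $n_0$.

Assume \eqref{eq:induction} for some $j$, and write $N=N_j$ and $\delta=N^{-n}$. Let $G$ be the union of the $\delta$-cubes contained in $B_{r_j}(z)$ on which $u^\delta>b_j+a_j$. By \eqref{eq:approx},
\[
|G|\le N^{-\gamma}+Ca_j^{-2}\delta^{2\sigma}\le N^{1-\gamma}=N^{-dn_0-4d^3}.
\]
So Theorem \ref{thm:escape} applies to $G$. In $k$ steps the chain of that theorem moves a distance of at most $kN^{-n_0}$, and
\[
r_j-r_{j+1}\ge\tfrac12N^{1-n_0}>(k+\sqrt d)\,N^{-n_0}.
\]
Hence, if it starts in $B_{r_{j+1}}(z)$, then up to time $k$ it visits only $\delta$-cubes contained in $B_{r_j}(z)\subset B_3$. When it is outside $G$ during this time, it is in $\{u^\delta\le b_j+a_j\}$. Thus \eqref{eq:hyp} holds with $F=B_{r_{j+1}}(z)$ and $b=b_j+a_j$. Lemma \ref{lem:transfer} with $a=a_j$ gives
\[
|\{u>b_{j+1}\}\cap B_{r_{j+1}}(z)|\le Ca_j^{-2}\delta^\sigma\le C\eps^{-2}j^4N^{-\gamma-1}\le(2N)^{-\gamma}.
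\]
The constants do not depend on $j$ or $J$, so all these inequalities hold once $J$ is large. This proves \eqref{eq:induction}. Letting $j\to\infty$, we see that $u\le u(z)+2\eps$ almost everywhere in $B_{2\eta}(z)$, where $2\eta=N_J^{1-n_0}$.

\emph{Step 2: a bound in $B_1$.} For all small $\delta$ we have $u^\delta\le u(z)+2\eps$ in $B_\eta(z)$. By Lemma \ref{lem:steer}, condition \eqref{eq:hyp} holds with $F=B_1$, $\cR=\{1\}$ and $b=u(z)+2\eps$, and with new constants $k,c$ which do not depend on $\delta$. Apply Lemma \ref{lem:transfer} with $a=\eps$ and let $\delta\to0$. We obtain $u\le u(z)+3\eps$ almost everywhere in $B_1$.

Since $\eps$ was arbitrary, $u(z)\ge\operatorname{ess\,sup}_{B_1}u$ for almost every $z\in B_1$.
\end{proof}

\begin{proposition}\label{prop:poincare}
For every $\eps>0$ there is $C_\eps$ such that, for all $\pi\in\cF$ and all $u\in H^\sigma(B_6)\cap C(B_6)$,
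\[
\int_{B_1}\int_{B_1}|u(x)-u(y)|^2\,dy\,dx\le C_\eps D_\pi(u)+\eps\,[u]_{\sigma,B_6}^2 .
\]
\end{proposition}

\begin{proof}
Suppose this fails for some $\eps$. Then there are $\pi^i\in\cF$ and functions $v_i$ with mean zero in $B_6$ for which the left-hand side equals $1$, while $D_{\pi^i}(v_i)\le1/i$ and $[v_i]^2_{\sigma,B_6}\le1/\eps$. Let $\chi\in C_c^\infty(B_6)$ be equal to $1$ in $B_5$. The functions $u_i=\chi v_i$ are bounded in $H^\sigma(\R^d)$ and supported in $B_6$. By the compact embedding into $L^2$, see \cite{DPV}, a subsequence satisfies \eqref{eq:limit}. Its limit is constant in $B_1$ by Lemma \ref{lem:const}. This contradicts the normalization.
\end{proof}

It remains to sum over scales. We use the following result of Dyda \cite{Dyd}, see also \cite{PS}. If $\Omega$ is a bounded connected Lipschitz open set and $\theta\in(0,1)$, then
\begin{equation}\label{eq:dyda}
[u]_{\alpha/2,\Omega}^2\le C(d,\alpha,\theta,\Omega)\int_\Omega\int_{|x-y|<\theta\dist(x,\partial\Omega)}\frac{|u(x)-u(y)|^2}{|x-y|^{d+\alpha}}\,dy\,dx .
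\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:all} and \ref{thm:low}]
In the setting of Theorem \ref{thm:all} let $\cF$ be the tame family of Proposition \ref{prop:dual}. In the setting of Theorem \ref{thm:low} let $\cF$ be the family of all $\lambda$-fields, which is tame by Proposition \ref{prop:kakeya}. In both cases $\cF$ contains all fields $\pi^{z,r}$ and does not depend on the particular kernel. Take $\sigma=\alpha/4$ and $M=|m|$.

Let $u\in H^{\alpha/2}(\Omega)\cap C(\Omega)$, and put
\[
F_x(h)=\one_\Omega(x)\one_\Omega(x+h)|u(x+h)-u(x)|^2,\qquad\varrho(z)=\min\{\dist(z,\Omega^c),R_0\}.
\]
For $z\in\Omega$ and $r<\varrho(z)/12$ apply Proposition \ref{prop:poincare} to $u(z+r\,\cdot)$ and $\pi^{z,r}$. Using \eqref{eq:annulus}, we get
\begin{multline*}
r^{-2d}\int_{B_r(z)}\int_{B_r(z)}|u(x)-u(y)|^2\,dy\,dx\\
\le2\Lambda C_\eps r^{\alpha-d}\int_{B_{4r}(z)}\int_0^1\int_{\kappa r<|h|\le r}F_x(th)\,\nu_x(dh)\,t^M\,dt\,dx+\eps\,r^{2\sigma-d}[u]_{\sigma,B_{6r}(z)}^2 .
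\end{multline*}
Integrate this over all such pairs $(z,r)$ with respect to $r^{-1-\alpha}\,dr\,dz$. Call the three resulting terms $I_0$, $I_1$ and $I_2$, so that $I_0\le I_1+I_2$.

Suppose $\ell=|x-y|<\varrho(x)/100$, $r\in(2\ell,4\ell)$ and $z\in B_{r/2}(x)$. Then $x,y\in B_r(z)$ and $r<\varrho(z)/12$. Hence
\[
I_0\ge c\int_\Omega\int_{|x-y|<\varrho(x)/100}\frac{|u(x)-u(y)|^2}{|x-y|^{d+\alpha}}\,dy\,dx\ge c_1[u]_{\alpha/2,\Omega}^2 .
\]
The last step is trivial for $\Omega=\R^d$. For bounded $\Omega$ it follows from \eqref{eq:dyda}, since $\varrho\ge c\dist(\cdot,\partial\Omega)$.

By Fubini's theorem and (A3),
\[
I_1\le CC_\eps\log(1/\kappa)\int_\Omega\int_0^1\int_{|h|\le R_0}F_x(th)\,\nu_x(dh)\,t^M\,dt\,dx\le CC_\eps\,\cE_\Omega(u).
\]
Finally, since $2\sigma<\alpha$,
\[
I_2\le C\eps\int_\Omega\int_\Omega\frac{|u(x)-u(y)|^2}{|x-y|^{d+2\sigma}}\int_{|x-y|/12}^\infty r^{2\sigma-\alpha-1}\,dr\,dy\,dx\le c_2\,\eps\,[u]_{\alpha/2,\Omega}^2 .
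\]
The constants $c_1$ and $c_2$ do not depend on $\eps$. We choose $\eps=c_1/(2c_2)$ and absorb $I_2$, which is finite. This gives $[u]_{\alpha/2,\Omega}^2\le C\,\cE_\Omega(u)$ and proves Theorem \ref{thm:low}.

In the setting of Theorem \ref{thm:all}, Proposition \ref{prop:upper} gives the upper estimate. It also shows that $\cE_\Omega$ is continuous on $H^{\alpha/2}(\Omega)$, so the lower estimate extends to this space by density. If $\Omega=B_R(z)$ with $R\le R_0$, rescale to the unit ball. The rescaled kernel satisfies (A1)--(A4) with the same $\Lambda$ and with $R_0=1$, which gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:nik}}\label{sec:nik}

The idea is to change the function $\operatorname{sgn}(x_d)$ near two copies of a small Nikodym set, so that it becomes nearly constant along the chosen lines.

\begin{proof}
Suppose that $\cN$ is a Nikodym set of Hausdorff dimension less than $d-\alpha$.

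\emph{Step 1: from segments to lines.} For each $x$, some hyperplane with rational coefficients misses $x$ and cuts the segment belonging to $x$ transversally at an interior point. One such hyperplane works for a set of points $x$ of positive outer measure. Apply a projective transformation which sends it to infinity. We obtain a set $\cN_1$ of dimension less than $d-\alpha$ and a set $S$ of positive outer measure with the following property. Through each $x\in S$ there passes a line which lies in $\cN_1$ outside some ball $B_R(x)$.

After shrinking $S$, we may assume that $R$ is fixed and that all directions are at distance less than $1/(2d)$ from one unit vector. For each $j$ rotate $\cN_1$ so that this vector becomes $e_j$. Let $\cN_2$ be the union of all rational dilates and translates of these $d$ sets. It still has dimension less than $d-\alpha$.

Fix $r\in(0,1)$ and $j$. Consider the set of all $x$ for which there is $v$ with
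\[
|v-e_j|<\frac1{2d}\qquad\text{and}\qquad x+tv\in\cN_2\ \text{ for all }|t|>r .
\]
It contains all rational translates of a set of positive outer measure. Hence every Borel set which contains it has full measure.

\emph{Step 2: a cutoff function.} Cover $\cN_2$ by balls $B_{r_l}(z_l)$ with $\sum_lr_l^{d-\alpha}\le r$, and let
\[
\phi_L(x)=\max_{l\le L}\min\{1,(2-|x-z_l|/r_l)_+\}.
\]
These functions are Lipschitz, and they increase to $1$ on $\cN_2$. The squared difference of two maxima is at most the sum of the squared differences. Therefore $\|\phi_L\|_2^2+[\phi_L]_{\alpha/2}^2\le Cr$.

Consider the bounded Borel functions
\[
x\mapsto\inf_v\int_{|t|>r}(1-\phi_L(x+tv))^2\,\frac{dt}{|t|^{1+\alpha}},
\]
where $v$ runs over the rational vectors with $|v-e_j|<1/(2d)$. The integral is continuous in $v$. So by Step 1 these functions decrease to $0$ almost everywhere as $L\to\infty$. We can thus fix $\phi=\phi_L$ and Borel maps $v_j$ with $|v_j(x)-e_j|<1/(2d)$ such that
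\begin{equation}\label{eq:lines}
\int_{B_2}\int_{|t|>r}\big(1-\phi(x+tv_j(x))\big)^2\,\frac{dt}{|t|^{1+\alpha}}\,dx\le r\qquad\text{for }j=1,\dots,d .
\end{equation}

\emph{Step 3: the test function.} For $\zeta\in B_1$ define
\[
\big(w(x),a_j(x)\big)=\begin{cases}\big(1-2\phi(x-\zeta),\ v_j(x)\big)&\text{if }x_d>0,\\[2pt] \big(2\phi(x)-1,\ v_j(x-\zeta)\big)&\text{if }x_d\le0 .\end{cases}
\]
The matrix with columns $a_j$ satisfies $\|A-I\|\le1/2$. We estimate the mean of $\cE_{B_1}(w)$ over $\zeta\in B_1$ for the kernel \eqref{eq:matrix}. Write $y=x+ta_j(x)$.

Suppose first that $x$ and $y$ lie in the same half-space. In the upper one, keep $x$ fixed and integrate over $\zeta$. In the lower one, keep $x-\zeta$ fixed and integrate over $\zeta$. In both cases the direction stays fixed while the argument of $\phi$ is translated. By Plancherel's theorem these pairs contribute at most
\[
C\sup_{|a|\le2}\int_\R\|\phi(\cdot+ta)-\phi\|_2^2\,\frac{dt}{|t|^{1+\alpha}}\le C[\phi]_{\alpha/2}^2\le Cr .
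\]

Suppose next that $x$ and $y$ lie in different half-spaces, so that $|t|\ge|x_d|/2$. As $|w|\le1$ and $\alpha<1$, the points with $|x_d|\le2r$ contribute at most $Cr^{1-\alpha}$. For the other points we have $|t|>r$ and
\[
|w(x)-w(y)|\le\begin{cases}2(1-\phi(y))+2\phi(x-\zeta)&\text{if }x_d>0,\\ 2(1-\phi(y-\zeta))+2\phi(x)&\text{if }x_d\le0 .\end{cases}
\]
By \eqref{eq:lines} they contribute at most $Cr+Cr^{-\alpha}\|\phi\|_2^2\le Cr^{1-\alpha}$. Hence we can fix $\zeta$ with $\cE_{B_1}(w)\le Cr^{1-\alpha}$.

Finally let $\chi(x)=\min\{1,|x_d|/r\}$ and $u=\chi w$. The function $u$ is Lipschitz, because $\chi$ vanishes on $\{x_d=0\}$. Since $\chi$ depends only on $x_d$, one-dimensional scaling gives $\cE_{B_1}(\chi)\le Cr^{1-\alpha}$. Therefore
\[
\cE_{B_1}(u)\le2\cE_{B_1}(\chi)+2\cE_{B_1}(w)\le Cr^{1-\alpha},
\]
with $C$ independent of $r$. On the other hand $u\to\operatorname{sgn}(x_d)$ in $L^2(B_1)$ as $r\to0$, so $[u]_{\alpha/2,B_1}$ stays bounded away from zero. This contradicts the hypothesis.
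\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} R.~F. Bass and Z.-Q. Chen, \emph{Regularity of harmonic functions for a class of singular stable-like processes}, Math. Z. \textbf{266} (2010), 489--503.

\bibitem{BH} K.-U. Bux and S. Hepp, \emph{Comparability for quadratic forms with space-dependent singular measures}, arXiv:2611.11553 (2026).

\bibitem{BKS} K.-U. Bux, M. Kassmann and T. Schulze, \emph{Quadratic forms and Sobolev spaces of fractional order}, Proc. Lond. Math. Soc. \textbf{119} (2019), 841--866.

\bibitem{Cha} J. Chaker, \emph{Regularity of solutions to anisotropic nonlocal equations}, Math. Z. \textbf{296} (2020), 1135--1155.

\bibitem{CS} J. Chaker and L. Silvestre, \emph{Coercivity estimates for integro-differential operators}, Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper No. 106.

\bibitem{Cor} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977), 1--22.

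\bibitem{DPV} E. Di Nezza, G. Palatucci and E. Valdinoci, \emph{Hitchhiker's guide to the fractional Sobolev spaces}, Bull. Sci. Math. \textbf{136} (2012), 521--573.

\bibitem{Dyd} B. Dyda, \emph{On comparability of integral forms}, J. Math. Anal. Appl. \textbf{318} (2006), 564--577.

\bibitem{DK} B. Dyda and M. Kassmann, \emph{Regularity estimates for elliptic nonlocal operators}, Anal. PDE \textbf{13} (2020), 317--370.

\bibitem{Han} T.~S. Han, \emph{Nonnegative entropy measures of multivariate symmetric correlations}, Information and Control \textbf{36} (1978), 133--156.

\bibitem{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{IS} C. Imbert and L. Silvestre, \emph{The weak Harnack inequality for the Boltzmann equation without cut-off}, J. Eur. Math. Soc. \textbf{22} (2020), 507--592.

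\bibitem{Mat} P. Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.

\bibitem{PS} M. Prats and E. Saksman, \emph{A T(1) theorem for fractional Sobolev spaces on domains}, J. Geom. Anal. \textbf{27} (2017), 2490--2538.

\bibitem{Tao99} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\bibitem{Tao16} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655 (2025).

\end{thebibliography}

\end{document}
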